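\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ub}{\overline{u}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
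\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textbf{Global Exact Controllability of the Navier--Stokes System
by a Force of Fixed Direction}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier--Stokes system with the no-slip condition in a smooth
bounded domain of dimension two or three. The control is a force with a single
nonzero component, supported in an arbitrary open set. We prove that it steers
every initial state exactly to every trajectory in any positive time. In
dimension three the linearized system need not be controllable by such a
force, and the earlier result of Coron and Lissy concerns small data and the
target zero. Near a trajectory, our control is bounded by any power less than
$1/2$ of the initial distance, and no power above $1/2$ is possible in
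general. The proof combines a Carleman inequality that observes only the
strain, a weighted bootstrap for the control, and fast oscillations that
supply the missing components.

\vspace{0.3cm}

\textbf{Keywords:}~exact controllability, Navier--Stokes system, vanishing
components, Carleman inequality, Reynolds stress.

\vspace{0.3cm}

\textbf{AMS subject classifications:}~93B05, 93C20, 35Q30, 76D55.
\end{abstract}

\section{Introduction and main results}

Let $N\in\{2,3\}$, and let $\Omega\subset\R^N$ be a bounded connected open set
whose boundary $\Gamma$ is of class $C^\infty$, with outer normal $\nn$. Fix a
nonempty open set $\omega\subset\Omega$, a unit vector $e\in\R^N$ and a time
$T>0$, and put $Q=\Omega\times(0,T)$, $\Sigma=\Gamma\times(0,T)$. The norms of
$L^p(\Omega)$ and $L^p(Q)$ are written $|\cdot|_p$ and $\|\cdot\|_p$. Let
$\cV$ be the space of solenoidal fields in $C_c^\infty(\Omega)^N$, and let
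$H$, $X$, $V$ be its closures in $L^2$, $L^4$, $H^1$, respectively. We write
$P$ for the orthogonal projection onto $H$ and $A=-P\Delta$ for the Stokes
operator. We use the conventions $(\nabla y)_{ij}=\partial_jy_i$ and
$(\dv M)_i=\sum_j\partial_jM_{ij}$, and set
\[
Dy=\tfrac12\left(\nabla y+(\nabla y)^{\top}\right),\qquad
\cN(u)=\partial_tu-\Delta u+u\cdot\nabla u .
\]

Our subject is the system
\begin{equation}\label{e}
\begin{cases}
\cN(u)+\nabla p=\mathbf{1}_\omega h\,e,\quad \dv u=0 & \text{in } Q,\\
u=0 & \text{on } \Sigma,\\
u(\cdot,0)=u_0 & \text{in } \Omega,
\end{cases}
\end{equation}
in which the control $h=h(x,t)$ is real valued. For $u_0\in V$, a
\textit{strong solution} is a solution in
$L^2(0,T;H^2(\Omega)^N)\cap H^1(0,T;L^2(\Omega)^N)$. It is unique when it
exists. A \textit{trajectory} $\ub$ is a strong solution on $[0,T]$ of the free
system, that is, of \eqref{e} with $h=0$ and some initial value in $V$. System
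\eqref{e} is \textit{globally exactly controllable to $\ub$} if for each
$u_0\in V$ some control produces a strong solution with $u(T)=\ub(T)$. It is
\textit{locally} exactly controllable if this holds for $u_0$ near $\ub(0)$.

\begin{remark}\label{rem-ball}
The question cannot be decided by linearization. Let $\Omega\subset\R^3$ be a
ball centered at the origin. Then $A$ has an eigenfunction of the form
$\varphi(x)=c(|x|)\,e\times x$, with eigenvalue $\lambda_\varphi$. Since
$\varphi\cdot e=0$, solutions of \eqref{e} satisfy
\[
\frac{d}{dt}\int_\Omega u\cdot\varphi+\lambda_\varphi\int_\Omega u\cdot\varphi
=\int_\Omega u\otimes u:\nabla\varphi .
\]
Thus the control reaches this mode only through the nonlinear term. If
$u_0=\delta\varphi$ and $u(T)=0$, the energy inequality gives
$\delta\le C(\delta+\|h\|_2)^2$. Hence $\|h\|_2\geq c\,\delta^{1/2}$ for small
$\delta>0$.
\end{remark}

When all $N$ components of the force are available, local exact controllability
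to trajectories is due to Imanuvilov \cite{imanuvilov} and to
Fern\'andez-Cara, Guerrero, Imanuvilov and Puel \cite{fgip1}. In \cite{fgip2}
one component was removed, under a geometric condition which requires $\omega$
to touch $\Gamma$. For arbitrary $\omega$, null controllability with $N-1$
components was proved by Coron and Guerrero \cite{cg} for the Stokes system,
and locally by Carre\~no and Guerrero \cite{carreno} for the nonlinear one. See
\cite{chaves} for the optimal cost in small time. With one component in
dimension three, Lions and Zuazua \cite{lz} showed that the Stokes system may
fail to be approximately controllable. Coron and Lissy \cite{cl} nevertheless
proved that \eqref{e} is locally null controllable, by the return method and a
computer-assisted algebraic computation. Their theorem is the closest one to
ours. It leaves open both the case of a nonzero trajectory and that of large
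data.

For large data, Nersesyan \cite{nersesyan} obtained approximate controllability
on the three-dimensional torus by a one-component force, which is not
localized. Global results with localized controls, such as
\cite{coron,cf,cms}, use all the components and concern manifolds without
boundary or Navier slip conditions. The no-slip case goes back to J.-L. Lions
\cite{lions}. In \cite{cmsz} it is treated in a rectangle, with the help of an
additional small force distributed in the domain. We know of no published
global result for a general no-slip domain on which we could build, so we prove
everything that we need in this direction.

\bigskip

We start from the method used by Guo and Zhang \cite{gz} to control the
Keller--Segel system by one force, which has roots in
\cite{teresa,gonzalez,barbu}. They absorb a second order coupling by giving
different powers of the weight to the two unknowns in a Carleman inequality,
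and remove the unobserved unknown by a local energy estimate. They then use the
gap between the weights $e^{2s\alpha}$ and $e^{\frac32s\alpha}$ to bootstrap
the regularity of the control, keeping track of its cost as a function of time.
By Remark \ref{rem-ball}, this cannot work for the linearization of \eqref{e}.
We apply it instead to
\begin{equation}\label{lin}
\partial_ty+Ay+P\dv(\ub\otimes y+y\otimes\ub)=P\dv R,\qquad y(t_0)=y_0,
\end{equation}
where the control $R$ is a \emph{symmetric matrix} supported in $\omega$. The
adjoint system is
\begin{equation}\label{adj}
-\partial_t\phi-\Delta\phi-2(D\phi)\ub+\nabla\pi=0,\quad \dv\phi=0,\quad
\phi|_\Gamma=0,
\end{equation}
and the observed quantity is $D\phi$. The two coupled unknowns will be $D\phi$
and $\Delta\phi$.

After shrinking $\omega$, we may and do assume that it is a ball with
$\overline\omega\subset\Omega$. We fix balls
$\omega_0\Subset\omega_1\Subset\omega_2\Subset\omega$. The linear result is as
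follows.

\begin{theorem}\label{th-lin}
Let $\ub$ be a trajectory, $0<\ell\le1$, $[t_0,t_0+\ell]\subset[T/2,T]$ and
$y_0\in H$. There is a symmetric
$R\in C^\infty(\Omega\times\R)^{N\times N}$, supported in
$\omega_2\times[t_0,t_0+\ell]$, such that the solution of \eqref{lin} satisfies
$y(t_0+\ell)=0$ and
\[
\|R\|_{C^k}\le e^{C_k/\ell^{10}}|y_0|_2\qquad\text{for every }k\ge0 .
\]
The constants $C_k$ do not depend on $t_0$, $\ell$ or $y_0$.
\end{theorem}

A symmetric matrix is, up to a pressure, the Reynolds stress of fast waves, and
a force parallel to $e$ can sustain such waves. Replacing $R$ by waves leaves
an error which is superlinear in the data. The explicit cost in Theorem
\ref{th-lin} allows us to repeat the operation on shorter and shorter
intervals. This iteration takes the place of the fixed point argument in
\cite{gz}.

\begin{theorem}\label{th-loc}
Let $\ub$ be a trajectory, $k\geq0$ an integer and $0<\mu<1/2$. There are
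$\delta,C>0$ such that, for each $u_0\in V$ with $|u_0-\ub(0)|_4\le\delta$,
there is $h\in C^k(\overline Q)$, supported in $\omega\times(0,T]$, for which
\eqref{e} has a strong solution with $u(T)=\ub(T)$, and
\[
\|h\|_{C^k}\le C|u_0-\ub(0)|_4^{\mu}.
\]
\end{theorem}

By Remark \ref{rem-ball}, the estimate is false in general for $\mu>1/2$. Our
main theorem removes the smallness assumption. It places no condition on the
shape of $\Omega$, the position of $\omega$ or the direction $e$.

\begin{theorem}\label{th-glo}
Let $T>0$ and $u_0\in V$.
\begin{itemize}
\item[(i)] The final values $u(T)$ of the strong solutions of \eqref{e} with
$h\in C_c^\infty(\omega\times(0,T))$ are dense in $X$.
\item[(ii)] For every trajectory $\ub$ and every $k\ge 0$ there is
$h\in C^k(\overline Q)$, supported in $\omega\times(0,T]$, for which \eqref{e}
has a strong solution with $u(T)=\ub(T)$.
\end{itemize}
\end{theorem}

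In dimension three, the existence of the strong solution up to time $T$ is part
of the conclusion. If $u_0$ is only in $H$, one first follows a free Leray
solution until a time at which it belongs to $V$.

Several other ideas are borrowed. Applying Carleman inequalities to derivatives
that satisfy no boundary condition is a technique of \cite{guerrero,cg}; see
also \cite{dl1,dl2}. The creation of forces by oscillations is taken from
Agrachev and Sarychev \cite{as}, Shirikyan \cite{shirikyan} and convex
integration \cite{nash,dls}. Iterations in time are surveyed in
\cite{marbach}. Lemma \ref{return} is a form of Coron's return method
\cite{coron}. The slip law \eqref{slip} is the classical law of steady
streaming, derived formally by Rayleigh and, in three dimensions, by Nyborg;
see \cite{nyborg,riley}.

\bigskip

Section 2 gathers the tools. Theorems \ref{th-lin}, \ref{th-loc} and
\ref{th-glo} are proved in Sections 3, 4 and 5. The letter $C$ stands for a
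constant that may change from line to line. It never depends on the parameters
$\ell$, $\eps$, $\delta$, $\Lambda$ of the proof in which it occurs.

\section{Preliminaries}

We recall some standard facts; see \cite{temam,sohr}.

\begin{itemize}
\item[(i)] \textit{Linear regularity.} One has
$\|y\|_{H^{k+2}}\le C\|Ay\|_{H^k}$. Consider $\partial_ty+Ay+PLy=PF$, where $L$
is a first order operator in $x$ with coefficients smooth on
$\overline\Omega\times[T_1,T]$, on a subinterval with left end $s$. If $F=0$,
then
\begin{equation}\label{smooth}
\|\partial_t^jy(t)\|_{H^k}\le C(t-s)^{-C}|y(s)|_2,\qquad C=C(j,k).
\end{equation}
If $y$ is smooth and vanishes to infinite order at $t=s$, then
\begin{equation}\label{mr}
\|y\|_{H^{2j+2,j+1}}\le C_j\|F\|_{H^{2j,j}},\qquad
H^{2j,j}=L^2_tH_x^{2j}\cap H_t^jL_x^2 .
\end{equation}
The constants do not depend on the subinterval. Smooth Dirichlet data with zero
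total flux have smooth solenoidal extensions. If such data and $F$ are smooth
and vanish near the initial time, the solution starting from zero is smooth.

\item[(ii)] \textit{Semigroup estimates.} The operator $-A$ generates a bounded
analytic semigroup on $X$ (\cite{giga}). Let $|\cdot|_{-k}$ be the norm of the
dual of $H^k(\Omega)$. For a matrix $F\in L^2$, define $P\dv F$ as the
functional $\varphi\mapsto-\int F:\nabla\varphi$ on $V$. Then
$|A^{-1/2}P\dv F|_2\le|F|_2$ and $|A^{-1}P\dv F|_2\le C|F|_{-1}$. Since
$D(A^{3/8})\subset H^{3/4}\subset L^4$, the norm $|e^{-tA}P\dv F|_4$ is bounded
by $Ct^{-7/8}|F|_2$ and by $Ct^{-11/8}|F|_{-1}$. Therefore
\begin{equation}\label{sg}
|e^{-tA}P\dv F|_4\le
C\min\left\{t^{-7/8}|F|_2,\ t^{-15/16}|F|_2^{7/8}|F|_{-1}^{1/8}\right\}.
\end{equation}
We set $\cT F(t)=\int_0^te^{-(t-s)A}P\dv F(s)\,ds$.

\item[(iii)] \textit{Strong solutions.} For $u_0\in V$ and a force in $L^2(Q)$,
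the strong solution exists locally and persists as long as $|u|_4$ is bounded.
It is smooth on $\overline\Omega\times(0,T]$ if the force and the boundary data
are smooth. In particular, trajectories are smooth for $t>0$.

\item[(iv)] \textit{Remainders.} Let $u^a$ be smooth and solenoidal, with
$\cN(u^a)+\nabla p^a=f+E$. Then $u^a+r$ solves the system with force $f$ and
the boundary values of $u^a$ if $r(t)\in V$ and
\[
\partial_tr+Ar+P(u^a\cdot\nabla r+r\cdot\nabla u^a+r\cdot\nabla r+E)=0 .
\]
The strong solution $r$ persists as long as $|\nabla r|_2$ is bounded, and
\begin{align}
\frac12\frac d{dt}|r|_2^2+|\nabla r|_2^2
&=-\int_\Omega(r\cdot\nabla u^a+E)\cdot r,\label{en0}\\
|\partial_tr|_2^2+\frac d{dt}|\nabla r|_2^2
&\le2|u^a\cdot\nabla r+r\cdot\nabla u^a+E|_2^2+C|\nabla r|_2^6 .\label{en1}
\end{align}
For \eqref{en1}, expand $|\partial_tr+Ar|_2^2$ and use
$|r|_\infty^2\le C|\nabla r|_2|Ar|_2$.
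\end{itemize}

\begin{lemma}\label{pert}
Let $\sup_t|b|_4\le M$. There is $C=C(M,T)\ge1$ with the following property. If
$T'\le T$ and $r\in C([0,T');X)$ satisfies
$r=r_0-\cT(b\otimes r+r\otimes b+r\otimes r)$ with $\sup_t|r_0|_4\le1/(2C)$,
then $\sup_t|r|_4\le C\sup_t|r_0|_4$.
\end{lemma}

\begin{proof}
As long as $|r|_4\le1$, \eqref{sg} gives
$|r(t)|_4\le|r_0(t)|_4+C(2M+1)\int_0^t(t-s)^{-7/8}|r(s)|_4ds$. The singular
Gronwall lemma (\cite[Section 7.1]{henry}) gives the asserted bound, which is
at most $1/2$. The claim follows by continuity.
\end{proof}

By Lemma \ref{pert} and (iii), a strong solution on $[0,T]$ survives small
perturbations of $u_0\in V$ in the norm of $X$ and of the force in $L^2(Q)$,
and it changes by a proportional amount in $C([0,T];X)$.

Let $S(t,s)$, $T/2\le s<t\le T$, be the evolution operator of \eqref{lin} with
$R=0$. The same Gronwall lemma shows that it is uniformly bounded on $X$, and
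gives the first of the bounds
\begin{equation}\label{oseen}
|S(t,s)P\dv F|_4\le C(t-s)^{-7/8}|F|_2,\qquad
|S(t,s)P\dv F|_4\le C_m(t-s)^{-C_m}|F|_{-m}.
\end{equation}
For the second, apply \eqref{smooth} to \eqref{adj} on the first half of
$(s,t)$ to get an $L^2$ bound by duality. Then apply \eqref{smooth} to
\eqref{lin} on the second half.

The next proposition turns oscillations into forces.

\begin{proposition}\label{relax}
Let $v$ be a strong no-slip solution on $[0,T]$ with $v(0)=u_0$ and force
$f-\dv M$, where $M$ is smooth. Let $f_n\in L^2(Q)^N$, and let $w_n$ solve
$\partial_tw_n+Aw_n=Pf_n$, $w_n(0)=0$. Suppose that $(w_n)$ is bounded in
$C([0,T];X)$, that $|w_n(T)|_4\to0$, and that $w_n\to0$ and
$w_n\otimes w_n\to M$ in $\mathcal D'(Q)$. Then, for large $n$, the no-slip
solution $u_n$ with initial value $u_0$ and force $f+f_n$ is strong on $[0,T]$,
and $u_n(T)\to v(T)$ in $X$.
\end{proposition}

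\begin{proof}
The field $r=u_n-v-w_n$ satisfies the equation of Lemma \ref{pert} with
$b=v+w_n$ and $r_0=-\cT E_n$, where
\[
E_n=v\otimes w_n+w_n\otimes v+w_n\otimes w_n-M\to0
\quad\text{weakly$^*$ in }L^\infty(0,T;L^2).
\]
The operator $\cT:L^\infty(0,T;L^2)\to C([0,T];X)$ is compact. Indeed, the part
of the integral with $t-s<\delta$ has norm $O(\delta^{1/8})$, and the rest is
bounded into the Lipschitz functions with values in $D(A)$. Hence
$\cT E_n\to0$ in $C([0,T];X)$. Lemma \ref{pert} and (iii) finish the proof.
\end{proof}

\section{Proof of Theorem \ref{th-lin}}

We translate time so that the interval is $(0,\ell)$. In this section double
integrals are taken over $\Omega\times(0,\ell)$, unless another spatial set is
indicated. Choose $\beta\in C^\infty(\overline\Omega)$ with $\beta>0$ in
$\Omega$, $\beta=0$ on $\Gamma$, $\max\beta=1$ and $\nabla\beta\ne0$ on
$\overline\Omega\setminus\omega_0$ (\cite[Lemma 1.1]{fi}). Put
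\[
\alpha=\frac{e^{\lambda\beta}-e^{2\lambda}}{t^5(\ell-t)^5},\qquad
\alpha_0=\min_{\overline\Omega}\alpha=\alpha|_\Gamma,\qquad
\sigma=\frac{s}{t^5(\ell-t)^5}.
\]
For $s\ge1$ and $\ell\le1$ we have $\sigma\ge s$ and $|\sigma'|\le5\sigma^{6/5}$.

\begin{lemma}\label{known}
For each sufficiently large $\lambda$ there are $C,s_0\ge1$ such that, for
$\ell\le1$, $s\ge s_0$ and every smooth $\psi$,
\begin{multline}\label{carp}
\iint e^{2s\alpha}(\sigma^3|\psi|^2+\sigma|\nabla\psi|^2)
\le C\iint e^{2s\alpha}|\partial_t\psi+\Delta\psi|^2\\
+C\iint_\Gamma\sigma e^{2s\alpha_0}|\partial_\nn\psi|^2
+C\iint_{\omega_0}\sigma^3e^{2s\alpha}|\psi|^2 .
\end{multline}
Moreover, for each $t\in(0,\ell)$ and $\varphi\in H^2(\Omega)\cap H_0^1(\Omega)$,
\begin{equation}\label{care}
\int_\Omega e^{2s\alpha}(\sigma^3|\varphi|^2+\sigma|\nabla\varphi|^2)
\le C\int_\Omega e^{2s\alpha}|\Delta\varphi|^2
+C\int_{\omega_0}\sigma^3e^{2s\alpha}|\varphi|^2 .
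\end{equation}
\end{lemma}

Inequality \eqref{carp} is \cite[Theorem 1]{fggp}, in the version with a higher
power of $t(\ell-t)$ given in \cite{dl1} and \cite[Lemma 2.1]{dl2}. The
condition there is $s\geq C(\ell^5+\ell^{10})$. Inequality \eqref{care} is the
usual elliptic Carleman inequality (\cite{fi,ip}). We fix $\lambda$ so large
that, in addition, $\alpha\le\frac78\alpha_0$.

\begin{proposition}\label{carleman}
There are $s$ and $C$, independent of $t_0$ and $\ell$, such that every
solution of \eqref{adj} with $\phi(\ell)\in H$ satisfies
\begin{equation}\label{car}
\iint e^{2s\alpha_0}|\phi|^2\le C\iint_{\omega_1}e^{\frac32s\alpha_0}|D\phi|^2,
\qquad
|\phi(0)|_2^2\le e^{C/\ell^{10}}\iint_{\omega_1}e^{\frac32s\alpha_0}|D\phi|^2 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{smooth}, $\phi$ is smooth for $t<\ell$, and its derivatives grow at
most like powers of $(\ell-t)^{-1}$. So the weighted integrals below are
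finite, and \eqref{carp} extends to derivatives of $\phi$ by a cutoff near
$t=\ell$. Until $s$ is fixed, constants are independent of $s$. Put
$Z=D\phi$, $\psi=\Delta\phi$ and
\[
I=\iint e^{2s\alpha}(\sigma^3|\psi|^2+\sigma|\nabla\psi|^2).
\]
Since $\phi$ vanishes on $\Gamma$,
\begin{equation}\label{h2}
\int_0^\ell\sigma^3e^{2s\alpha_0}\|\phi\|_{H^2}^2\,dt\le CI .
\end{equation}
Apply to \eqref{adj} the operator $\Delta-\nabla\dv$, which annihilates
gradients. In
$2(D\phi)\ub=\ub\cdot\nabla\phi+\sum_j\ub_j\nabla\phi_j$, the terms in which
both new derivatives fall on $\phi$ add up to $\ub\cdot\nabla\psi$. The other
terms contain only $Z$ and $\nabla Z$. We obtain the coupled system
\begin{equation}\label{coupled}
|\partial_t\psi+\Delta\psi|\le C(|\nabla\psi|+|\nabla Z|+|Z|),\qquad
\Delta Z=D\psi,\qquad \psi=2\dv Z .
\end{equation}

We first estimate $Z$. Let $\chi\in C^\infty(\R)$ vanish near $0$ and equal $1$
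on $[1,\infty)$, and apply \eqref{care} to $\varphi=\chi(\sigma\beta)Z$. On the
strip $\{\sigma\beta\le1\}$ we have $e^{2s\alpha}\le Ce^{2s\alpha_0}$, and the
integral of $|Z|^2$ over this strip is at most $C\sigma^{-1}\|Z\|_{H^1}^2$.
Hence
\[
\int_\Omega e^{2s\alpha}|\Delta\varphi|^2\le
C\int_\Omega e^{2s\alpha}|\nabla\psi|^2
+C\sigma^3e^{2s\alpha_0}\|\phi\|_{H^2}^2 .
\]
Divide \eqref{care} by $\sigma$, add the contribution of the strip, integrate
in time and use \eqref{h2}. This gives
\begin{equation}\label{zest}
\iint e^{2s\alpha}(|\nabla Z|^2+|Z|^2)\le
Cs^{-1}I+C\iint_{\omega_0}\sigma^2e^{2s\alpha}|Z|^2 .
\end{equation}

Next we treat the boundary term of \eqref{carp}. Let
$\rho=\sigma^{3/10}e^{s\alpha_0}$, so that
$|\rho'|\le C\sigma^{3/2}e^{s\alpha_0}$. The field $\rho\,\partial_t\phi$ solves
\eqref{adj} with the source $-\rho'\partial_t\phi+2\rho(D\phi)\partial_t\ub$,
and $|\partial_t\phi|_2\le C\|\phi\|_{H^2}$. By \eqref{mr} and \eqref{h2},
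$\int\rho^2\|\partial_t\phi\|_{H^2}^2\le CI$. Stationary regularity and
interpolation give
$\|\phi\|_{H^4}\le C(\|\partial_t\phi\|_{H^2}+\|\phi\|_{H^2})$, whence
$\int\rho^2\|\phi\|_{H^4}^2\le CI$. Now
\[
\|\partial_\nn\psi\|_{L^2(\Gamma)}^2\le C\|\phi\|_{H^3}\|\phi\|_{H^4}
\le C\|\phi\|_{H^2}^{1/2}\|\phi\|_{H^4}^{3/2},
\]
and $\frac12\cdot\frac32+\frac32\cdot\frac3{10}=\frac65$. H\"older's inequality
therefore yields
\begin{equation}\label{bdry}
\iint_\Gamma\sigma e^{2s\alpha_0}|\partial_\nn\psi|^2\le Cs^{-1/5}I .
\end{equation}

Finally we remove the local term in $\psi$. Take
$0\le\xi\in C_c^\infty(\omega_1)$ equal to $1$ on $\omega_0$. The last identity
in \eqref{coupled} gives
\begin{equation}\label{local}
\iint\xi\sigma^3e^{2s\alpha}|\psi|^2
=-2\iint Z:\nabla(\xi\sigma^3e^{2s\alpha}\psi)
\le CI^{1/2}\Big(\iint_{\omega_1}\sigma^5e^{2s\alpha}|Z|^2\Big)^{1/2}.
\end{equation}
Insert \eqref{coupled}--\eqref{local} into \eqref{carp} and fix $s$ large. We
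get $I\le C\iint_{\omega_1}\sigma^5e^{2s\alpha}|Z|^2$. Since
$\sigma^5e^{2s\alpha}\le\sigma^5e^{\frac74s\alpha_0}\le Ce^{\frac32s\alpha_0}$,
the first inequality in \eqref{car} follows from \eqref{h2}. For the second,
integrate the energy estimate $|\phi(0)|_2^2\le C|\phi(t)|_2^2$ over
$(\ell/4,3\ell/4)$, where $e^{-2s\alpha_0}\le e^{C/\ell^{10}}$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th-lin}.}
Put $\varrho=e^{s\alpha_0/2}$, and take $0\le\xi\in C_c^\infty(\omega_2)$ equal
to $1$ on $\omega_1$. For $\eps>0$, let $\phi_\eps$ minimize
\[
\frac12\iint\xi\varrho^3|D\phi|^2+\frac\eps2|\phi(\ell)|_2^2
+\int_\Omega y_0\cdot\phi(0)
\]
among the solutions of \eqref{adj} with $\phi(\ell)\in H$. Let $y_\eps$ solve
\eqref{lin} with $R_\eps=-\xi\varrho^3D\phi_\eps$. Since
$\frac d{dt}\int y_\eps\cdot\phi=-\int R_\eps:D\phi$, the Euler--Lagrange
equation says that $y_\eps(\ell)=-\eps\phi_\eps(\ell)$. Testing it with
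$\phi_\eps$ and using \eqref{car}, we find
\begin{equation}\label{hum}
\iint\varrho^4|\phi_\eps|^2+\frac1\eps|y_\eps(\ell)|_2^2
\le e^{C/\ell^{10}}|y_0|_2^2 .
\end{equation}

Let $\mu_j=3-2^{-j}$ and $\zeta_j=\varrho^{\mu_j}\phi_\eps$ for $j\geq0$. These
fields vanish to infinite order at $t=0$ and $t=\ell$. The field $\zeta_{j+1}$
solves \eqref{adj} with the source $c_j(t)\zeta_j$, where
$c_j=-(\varrho^{\mu_{j+1}})'\varrho^{-\mu_j}$. Because $\mu_{j+1}>\mu_j$, the
function $c_j$ and each of its derivatives are bounded independently of $\ell$.
By \eqref{mr}, induction and \eqref{hum},
\[
\|\zeta_j\|_{H^{2j,j}}\le C_j\|\zeta_0\|_{L^2}\le e^{C_j/\ell^{10}}|y_0|_2 .
\]
Extend $R_\eps=-\xi\varrho^{3-\mu_j}D\zeta_j$ by zero in time. Sobolev's
embedding, with $j$ large, gives $\|R_\eps\|_{C^k}\le e^{C_k/\ell^{10}}|y_0|_2$
for every $k$. Along a sequence $\eps\to0$, $R_\eps$ converges in $C^\infty$ to
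some $R$ with the same bounds. By \eqref{hum}, the corresponding solution
vanishes at $t=\ell$. \hfill$\Box$

\section{Proof of Theorem \ref{th-loc}}

We begin with the waves that reproduce a given stress.

\begin{lemma}\label{waves}
Let $R\in C_c^\infty(\omega\times(0,T))^{N\times N}$ be symmetric, let
$\vartheta\in C_c^\infty(\omega\times(0,T))$ equal $1$ on $\supp R$, and let
$\eta>0$. Put $\fa_m=\eta\|\vartheta\|_{C^m}+\eta^{-1}\|R\|_{C^m}$. There is a
smooth function $\rho$ and, for every $\Lambda\ge1$, there are a smooth
solenoidal field $w$ and a smooth function $h$, all supported in
$\supp\vartheta$, such that $\partial_tw+Aw=P(he)$ and
\begin{gather*}
\|w\|_\infty\le C\fa_2,\qquad \|h\|_{C^k}\le C_k\Lambda^{k+2}\fa_{k+4},\\
|b\otimes w|_{-m}\le C_m\Lambda^{-m}\fa_{m+2}\|b\|_{C^m(\overline\Omega)},\qquad
|w\otimes w+R-\rho\,\mathrm{Id}|_{-1}\le C\Lambda^{-1}\fa_3^2
\end{gather*}
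for all $t$, all $k,m\geq0$ and all smooth fields $b$. The constants do not
depend on $R$, $\vartheta$ or $\eta$.
\end{lemma}

\begin{proof}
Call a vector oblique if it is neither parallel nor orthogonal to $e$. The
finite sums of matrices $\kk\otimes\kk$ with $\kk$ oblique form a convex cone.
This cone is dense in the cone of nonnegative symmetric matrices, so it
contains every positive definite matrix.

Write $R=\sum_lR_lM_l$ in a fixed basis $(M_l)$ of the symmetric matrices, and
fix $c$ such that all the matrices $c\,\mathrm{Id}\mp M_l$ are positive
definite. The functions $a_{l,\pm}=\frac12(\eta\vartheta\pm\eta^{-1}R_l)$
satisfy $a_{l,+}^2-a_{l,-}^2=R_l$. Hence
\[
\sum_{l,\pm}a_{l,\pm}^2(c\,\mathrm{Id}\mp M_l)=\rho\,\mathrm{Id}-R,
\qquad\rho=c\sum_{l,\pm}a_{l,\pm}^2 .
\]
It follows that $\rho\,\mathrm{Id}-R=\sum_ja_j^2\,\kk_j\otimes\kk_j$, where the
$\kk_j$ are fixed oblique vectors and each $a_j$ is one of the $a_{l,\pm}$.

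Choose nonzero vectors $\xi_j\perp\kk_j$ in the plane spanned by $e$ and
$\kk_j$, with pairwise different lengths. Then $|\xi_j|^2e-(\xi_j\cdot e)\xi_j$
is a nonzero multiple of $\kk_j$, which we write as $\sqrt2\,\kk_j/c_j$. Define
\[
\chi=\Lambda^{-2}\sum_jc_ja_j\cos(\Lambda\xi_j\cdot x),\qquad
w=\nabla(e\cdot\nabla\chi)-e\Delta\chi,\qquad h=-(\partial_t-\Delta)\Delta\chi .
\]
Then $\dv w=0$, the field $(\partial_t-\Delta)w-he$ is a gradient, and the
first two bounds hold. Moreover,
\[
w=\sum_{j,\pm}w_j^\pm e^{\pm i\Lambda\xi_j\cdot x},\qquad
\|w_j^\pm\|_{C^m}\le C_m\fa_{m+2},\qquad
\|w_j^\pm-a_j\kk_j/\sqrt2\|_\infty\le C\Lambda^{-1}\fa_2 .
\]
The third bound follows from $m$ integrations by parts. The terms of zero
frequency in $w\otimes w$ add up to
$\rho\,\mathrm{Id}-R+O(\Lambda^{-1}\fa_2^2)$. One integration by parts in the
other terms gives the fourth bound.
\end{proof}

Fix $k$ and $\mu$ as in Theorem \ref{th-loc}. Put
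$\theta=(\frac12-\mu)/(2k+4)\in(0,\frac18)$, and fix an integer $m\ge1/\theta$.

\begin{proposition}\label{step}
There is $C_0$ with the following property. Let $\ell\le1$,
$[t_0,t_0+3\ell]\subset[T/2,T]$ and $0<\eps\le e^{-C_0/\ell^{10}}$. If
$u(t_0)\in V$ and $|u(t_0)-\ub(t_0)|_4\le\eps$, then there is
$h\in C_c^\infty(\omega\times(t_0,t_0+3\ell))$ for which the solution is strong
on $[t_0,t_0+3\ell]$ and
\[
\|h\|_{C^k}\le\eps^\mu,\qquad \sup_t|u-\ub|_4\le\eps^{1/4},\qquad
|(u-\ub)(t_0+3\ell)|_4\le\eps^{1+\theta/16}.
\]
\end{proposition}

\begin{proof}
We write $a\lesssim b$ for $a\le e^{C/\ell^{10}}b$, with $C$ independent of
$C_0$. When $C_0$ is large, such a factor is absorbed by any fixed positive
power of $\eps$.

Let $y$ solve \eqref{lin} with $y_0=u(t_0)-\ub(t_0)$, where $R$ is given by
Theorem \ref{th-lin} on the middle third of the interval and is zero elsewhere.
Then $y=0$ on the last third, $\sup_t|y|_4\lesssim\eps$, and
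$\|R\|_{C^j}\lesssim\eps$ for each fixed $j$. Choose $\vartheta$ supported in
$\omega\times(t_0+\ell/2,t_0+5\ell/2)$, equal to $1$ on $\supp R$, with
$\|\vartheta\|_{C^j}\le C_j\ell^{-j}$. Apply Lemma \ref{waves} with
$\eta=\eps^{1/2}$ and $\Lambda=\eps^{-\theta}$. Then
$\fa_j\lesssim\eps^{1/2}$, so that
\[
\|w\|_\infty\lesssim\eps^{1/2},\qquad
\|h\|_{C^k}\lesssim\eps^{1/2-(k+2)\theta}=\eps^{\mu+(k+2)\theta}.
\]

Let $u$ be the solution with this control, and put $r=u-\ub-y-w$. Then
$r(t_0)=0$ and
\begin{equation}\label{req}
\partial_tr+Ar+P\dv(\ub\otimes r+r\otimes\ub)=-P\dv(E+G),
\end{equation}
where
\begin{align*}
E&=\ub\otimes w+w\otimes\ub+(w\otimes w+R-\rho\,\mathrm{Id}),\\
G&=(y+r)\otimes w+w\otimes(y+r)+(y+r)\otimes(y+r).
\end{align*}
Lemma \ref{waves} gives, uniformly in $t$,
\[
|E|_2\lesssim\eps^{1/2},\qquad |E|_{-1}\lesssim\eps^{1/2+\theta},\qquad
|E|_{-m}\lesssim\eps^{1/2+m\theta}+\eps^{1+\theta}\lesssim\eps^{1+\theta}.
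\]
Use Lemma \ref{pert}, with initial time $t_0$, $b=\ub+y+w$ and
$r_0=-\cT(E+y\otimes w+w\otimes y+y\otimes y)$. For large $C_0$ we have
$|b|_4\le\sup_t|\ub|_4+1$, and \eqref{sg} gives
$|r_0|_4\lesssim\eps^{1/2+\theta/8}$. Thus $u$ is strong on the whole interval,
and
\[
\sup_t|r|_4\lesssim\eps^{1/2+\theta/8},\qquad
\sup_t|G|_2\lesssim\eps^{1+\theta/8}.
\]

At the final time $y=w=0$, so $u-\ub=r$. In Duhamel's formula for \eqref{req},
estimate $G$ by the first inequality in \eqref{oseen}. Estimate $E$, which
vanishes for $t>t_0+5\ell/2$, by the second. This gives
$|r(t_0+3\ell)|_4\lesssim\eps^{1+\theta/8}$. The three assertions follow when
$C_0$ is large enough.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th-loc}.}
We may assume $u_0\neq\ub(0)$. Let $\ell_n=c/n^2$, where $0<c\le1$ and
$3\sum_{n\ge1}\ell_n\le T/2$, and put $t_n=T-3\sum_{j\ge n}\ell_j$. Take $h=0$
on $(0,t_1)$. For small $\delta$, Lemma \ref{pert} gives
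\[
|(u-\ub)(t_1)|_4\le\eps_1:=C|u_0-\ub(0)|_4 .
\]
Define $\eps_{n+1}=\eps_n^{1+\theta/16}$. Then $\log(1/\eps_n)$ grows
geometrically, while $\ell_n^{-10}$ grows polynomially. Hence
$\eps_n\le e^{-C_0/\ell_n^{10}}$ for all $n$ if $\delta$ is small.

Proposition \ref{step} can therefore be applied successively on the intervals
$[t_n,t_{n+1}]$. The sum $h$ of the resulting controls converges in $C^k$, and
$\|h\|_{C^k}\le\sum_n\eps_n^\mu\le C\eps_1^\mu$. On $[t_n,t_{n+1}]$ we have
$|u-\ub|_4\le\eps_n^{1/4}$. By fact (iii) of Section 2, $u$ is strong on
$[0,T]$, and $u(T)=\ub(T)$. \hfill$\Box$

\section{Proof of Theorem \ref{th-glo}}

We first allow a force with $N$ components and a tangential motion of the wall,
and then remove these extra controls. The motion of the wall is replaced by
streaming. The waves of Lemma \ref{waves} replace the force, except for its
resultant orthogonal to $e$ and its torque about $e$. These will be supplied by
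the pressure on the wall or, when $\Omega$ is a domain of revolution, partly by
friction on it.

A \textit{motion} is a triple $(u,f,g)$ of the following kind. The force $f$
belongs to $C_c^\infty(\omega\times(0,T))^N$. The wall velocity
$g\in C_c^\infty(\Gamma\times(0,T))^N$ is tangent to $\Gamma$. The field $u$ is
a strong solution on $[0,T]$ of
\[
\cN(u)+\nabla p=f,\quad\dv u=0,\quad u|_\Sigma=g,\quad u(0)=u_0 .
\]
A motion survives a $C^\infty$-small tangential change of $g$ supported in a
fixed compact subset of $\Sigma$, and $u(T)$ then changes little in $X$. This
follows from \eqref{en0}--\eqref{en1}, with $u^a$ equal to $u$ plus a
solenoidal extension of the change.

We write $F\equiv G$ if $F-G$ is a gradient plus a smooth field with compact
support in $\omega\times(0,T)$. Let $\cP=P\,C_c^\infty(\omega)^N$. A field
$W\in\cP$ is smooth, solenoidal and tangent to $\Gamma$. Outside a compact
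subset of $\omega$ it is a harmonic gradient. In particular,
$y\cdot\nabla W-(\nabla W)^\top y$ is supported in $\omega$ for every field $y$.

\begin{lemma}\label{runge}
\textup{(i)} $\{W(x):W\in\cP\}=\R^N$ for every $x\in\Omega$.

\textup{(ii)} The traces on $\Gamma$ of the fields in $\cP$ form a
$C^\infty$-dense subspace of
$\{\nabla_\Gamma\varphi:\varphi\in C^\infty(\Gamma)\}$.
\end{lemma}

\begin{proof}
(i) Suppose $\kk\cdot W(x)=0$ for all $W\in\cP$. Take balls $B\subset\omega$
and $B'\Subset\Omega$ with disjoint closures, $B'$ being centered at $x$. Let
$\varphi\in C_c^\infty(B')$ be radial with integral $1$. For
$F\in C_c^\infty(B)^N$, the mean value property gives
$0=\kk\cdot PF(x)=\int F\cdot P(\varphi\kk)$. So
$P(\varphi\kk)=\varphi\kk-\nabla\psi$ vanishes in $B$. As $\psi$ is harmonic in
the connected set $\Omega\setminus\overline{B'}$, it is constant there, and
$\int\nabla\psi=0$. Fields in $H$ have integral zero, hence $\kk=0$.

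(ii) We have $PF=F-\nabla\theta$, where $\Delta\theta=\dv F$ and
$\partial_\nn\theta=0$, so the trace of $PF$ is $-\nabla_\Gamma\theta$. Let a
distribution $\mathfrak m$ on $\Gamma$ annihilate all these $\theta$, constants
included. Let $\psi$ be a very weak solution of $\Delta\psi=0$,
$\partial_\nn\psi=\mathfrak m$ (\cite{lm}). Green's formula gives
$\int\nabla\psi\cdot F=0$ for all $F\in C_c^\infty(\omega)^N$. Thus $\psi$ is
constant and $\mathfrak m=0$. The Hahn--Banach theorem gives the claim.
\end{proof}

\begin{lemma}\label{return}
Let $(v,f,0)$ be a motion and $\zeta\in\cV$. There are motions
$(u,f',\nabla_\Gamma\psi)$, with $\psi\in C_c^\infty(\Gamma\times(0,T))$, for
which $u(T)$ is arbitrarily close to $v(T)+\zeta$ in $X$.
\end{lemma}

\begin{proof}
By Lemma \ref{runge}(i), the group generated by the flows of the fields in
$\cP$ has open orbits in $\Omega$, so it acts transitively. Hence $\supp\zeta$
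is covered by finitely many open sets $O_i$, each of which is mapped into
$\omega$ by a finite composition of such flows. Perform the first composition,
pause, undo it, and go on to the next. This gives a field
$W(x,s)=\sum_jc_j(s)W_j(x)$, with $W_j\in\cP$ and $c_j\in C_c^\infty(0,1)$,
whose flow satisfies $\Phi_1=\mathrm{id}$ and $\Phi_s(O_i)\subset\omega$ during
the $i$-th pause.

Write $\zeta=\sum\zeta_i$ with $\zeta_i\in C_c^\infty(O_i)^N$. Let $\chi_i(s)$
rise smoothly from $0$ to $1$ within the $i$-th pause, and define $y$ by
\[
(\nabla\Phi_s)^\top\,y(\Phi_s(\cdot),s)=v(T)+\sum_i\chi_i(s)\zeta_i .
\]
Then $\partial_sy+W\cdot\nabla y+(\nabla W)^\top y$ has compact support in
$\omega\times(0,1)$. Also $y=0$ on $\Gamma$, $y=v(T)$ near $s=0$, and
$y=v(T)+\zeta$ near $s=1$. Thus $Y=Py=y-\nabla q$ has the trace
$-\nabla_\Gamma q$, where $q=0$ near $s=0$ and $s=1$.

For small $\delta$, put $u^a=\delta^{-1}W+Y$ on $[T-\delta,T]$, evaluated at
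$s=(t-T+\delta)/\delta$. Its trace has the required form $\nabla_\Gamma\psi$.
Since $W\cdot\nabla\nabla q+(\nabla W)^\top\nabla q=\nabla(W\cdot\nabla q)$,
the terms of order $\delta^{-2}$ and $\delta^{-1}$ in $\cN(u^a)$ are $\equiv0$.
Therefore $\cN(u^a)\equiv E:=Y\cdot\nabla Y-\Delta Y$, which is bounded.

Take $u=v$ before $T-\delta$ and $u=u^a+r$ afterwards, where
$r(T-\delta)=v(T-\delta)-v(T)=O(\delta)$ in $V$. Since
$|u^a|+|\nabla u^a|\le C/\delta$, \eqref{en0} gives
$\sup|r|_2^2+\int|\nabla r|_2^2\le C\delta^2$. Then \eqref{en1} gives
$\sup|\nabla r|_2^2\le C+C\delta^2\sup|\nabla r|_2^4$ on every interval of
existence. By continuity, $|\nabla r|_2\le C$ up to time $T$ when $\delta$ is
small. By interpolation, $|r(T)|_4\to0$ as $\delta\to0$.
\end{proof}

For a tangent field $U$ on $\Gamma$, let $\nabla_UU$ be the tangential part of
$U\cdot\nabla U$, and put
\begin{equation}\label{slip}
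\cS(U)=-\tfrac14\nabla_UU-\tfrac12U\dv_\Gamma U .
\end{equation}
For $W\in\cP$ we write $\cS(W)=\cS(W|_\Gamma)$. If $U$ is a tangential
gradient, then
\begin{equation}\label{grad}
\nabla_UU=\tfrac12\nabla_\Gamma|U|^2,\qquad
U\dv_\Gamma U=\dv_\Gamma(U\otimes U)-\tfrac12\nabla_\Gamma|U|^2,
\end{equation}
where $\dv_\Gamma$ is the intrinsic divergence.

\begin{lemma}\label{slips}
If $\psi\in C_c^\infty(\Gamma\times(0,T))$, then $\nabla_\Gamma\psi$ is a
$C^\infty$ limit of finite sums $\sum_ja_j(t)^2\cS(W_j)$, where $W_j\in\cP$ and
the $a_j$ are smooth and supported in a fixed compact subset of $(0,T)$.
\end{lemma}

\begin{proof}
Approximate $\psi$ by sums of products $c(t)\varphi(x)$. With a fixed cutoff
$\vartheta(t)$ equal to $1$ on $\supp c$, we have
\begin{equation}\label{squares}
c=\Big(\frac{\vartheta+c}2\Big)^2-\Big(\frac{\vartheta-c}2\Big)^2 .
\end{equation}
By Lemma \ref{runge}(ii), it is thus enough to approximate a given
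$\nabla_\Gamma\varphi$ by sums $\sum\cS(U_j)$, where the $U_j$ are tangential
gradients. By \eqref{grad},
\[
\sum\cS(U_j)=-\tfrac12\dv_\Gamma M+\tfrac18\nabla_\Gamma\operatorname{tr}M,
\qquad M=\sum U_j\otimes U_j .
\]
For a smooth $\rho>0$, let the $U_j$ be the tangential gradients of the $2N$
functions $\Lambda^{-1}\sqrt\rho\cos\Lambda x_i$ and
$\Lambda^{-1}\sqrt\rho\sin\Lambda x_i$. Then
\[
M=\rho\,\mathrm{Id}_{T\Gamma}
+N\Lambda^{-2}\nabla_\Gamma\sqrt\rho\otimes\nabla_\Gamma\sqrt\rho,
\]
and $\sum\cS(U_j)\to\frac{N-5}8\nabla_\Gamma\rho$ in $C^\infty$ as
$\Lambda\to\infty$. Take $\rho=C-8\varphi/(5-N)$ with $C$ large.
\end{proof}

A \textit{rigid field} is an affine field $K$ with $DK=0$. If it is tangent to
$\Gamma$, it is a Killing field of $\Gamma$, and \eqref{grad} gives
\begin{equation}\label{killing}
\int_\Gamma(U\cdot K)\dv_\Gamma U=0\qquad\text{for every tangential gradient }U .
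\end{equation}

The next proposition removes one small term from the wall velocity. Its
threshold $c_0$ does not depend on the motion, so it can be applied any finite
number of times.

\begin{proposition}\label{stream}
There is $c_0=c_0(\Omega)>0$ with the following property. Let $W_0\in\cP$ and
$a\in C_c^\infty(0,T)$ satisfy $|aW_0|\le c_0$ on $\Sigma$, and let
$(v,f,g+a^2\cS(W_0))$ be a motion. Then there are motions $(u^\eps,f^\eps,g)$
with $u^\eps(T)\to v(T)$ in $X$ as $\eps\to0$.

If, moreover, $K$ is a rigid field tangent to $\Gamma$ and $aW_0\cdot K$ does
not vanish identically on $\Sigma$, these motions can be chosen so that
$\iint_Qf^\eps\cdot K\to0$.
\end{proposition}

\begin{proof}
Put $W=aW_0$ and $W^\sharp=aW_0^\sharp$, where $W_0^\sharp\in\cP$ is arbitrary
until Step 5. Their traces are denoted by $U$ and $U^\sharp$. Choose $t_0>0$
with $a=0$ on $[0,2t_0]$. We keep $u^\eps=v$ on $[0,2t_0]$ and work on
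$[t_0,T]$, where $v$ is smooth.

\medskip
\noindent\textit{Step 1: the ansatz.}
Let $d$ be the distance to $\Gamma$, and let $\nu=\nabla d$ in a collar of
$\Gamma$ where $d$ is smooth. Let $\chi$ be a cutoff supported in the collar
and equal to $1$ near $\Gamma$, and put $y_{\tan}=y-(y\cdot\nu)\nu$.

An \textit{interior profile} is a real trigonometric polynomial in a variable
$\tau$ with coefficients smooth in $(x,t)$. A \textit{layer profile} is a real
finite sum of terms $c(x,t)e^{il\tau}z^je^{-\varsigma z}$, $z\geq0$, with
$l\in\mathbb Z$, $j\geq0$, $\re\varsigma>0$, and $c$ smooth and supported in
the collar. We write $\av{y}$ for the mean in $\tau$, and $\tilde y$ or
$y^\sim$ for $y-\av y$. Profiles are evaluated at
\[
\tau=t/\eps^2,\qquad z=d(x)/\eps .
\]
In equations between profiles, $\partial_t$ and $\nabla$ are taken at fixed
$\tau$ and $z$.

For a layer profile $b$ with $b\cdot\nu=0$, put
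\[
B=-\int_z^\infty b\,dz',\qquad \cC b=\dv(B\otimes\nu-\nu\otimes B).
\]
After evaluation, $b+\eps\cC b$ is the divergence of the skew matrix
$\eps(B\otimes\nu-\nu\otimes B)$, so it is solenoidal. We have
$\cC b\cdot\nu=-\dv B$. On $\Gamma$ this equals $-\dv_\Gamma B$, which has
integral zero.

We look for
\[
u^a=\sum_{k=-1}^4\eps^k(u_k+\beta_k),\qquad
\beta_k=b_k+\cC b_{k-1},\qquad b_{-2}=b_4=0,
\]
where the $u_k$ are solenoidal interior profiles and the $b_k$ are layer
profiles with $b_k\cdot\nu=0$. We require
\begin{equation}\label{Bk}
u_0+\beta_0=g,\qquad u_k+\beta_k=0\quad(k\ne0)\qquad\text{for }x\in\Gamma,\ z=0 .
\end{equation}
With $\kappa=e^{i\pi/4}$, the leading terms are
\[
u_{-1}=W\cos\tau,\qquad b_{-1}=-\chi W_{\tan}\re e^{i\tau-\kappa z}.
\]
They satisfy \eqref{Bk} and $(\partial_\tau-\partial_z^2)b_{-1}=0$.

Consider first the terms of $\cN(u^a)$ that contain no layer profile. Those
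which involve only $u_{-1}$ are $\equiv0$. Furthermore,
\[
W\cdot\nabla y+y\cdot\nabla W\equiv\cB y:=W\cdot\nabla y-(\nabla y)^\top W,
\]
and $\cB$ annihilates gradients. So the interior equation of order
$\eps^{k-2}$ is
\begin{equation}\label{Ik}
\partial_\tau u_k+\cos\tau\,\cB u_{k-1}+H_{k-2}\equiv0,
\end{equation}
where $H_{-2}=H_{-1}=0$ and, for $k\ge0$,
\[
H_k=(\partial_t-\Delta)u_k+\sum_{i+j=k,\ i,j\ge0}u_i\cdot\nabla u_j .
\]

Now consider the terms that contain a layer profile. By \eqref{Bk}, the
function $m_k=d^{-1}(u_k+\cC b_{k-1}|_{z=0})\cdot\nu$ is smooth in the collar.
Since $d=\eps z$,
\[
u^a\cdot\nu=\sum_{k\ge0}\eps^k\gamma_k,\qquad
\gamma_k=(\cC b_{k-1}-\cC b_{k-1}|_{z=0})\cdot\nu+z\,m_{k-1}.
\]
Add a layer pressure $\sum_{k=0}^3\eps^{k-1}\pi_k$. The layer equation of order
$\eps^{k-2}$ is then
\begin{equation}\label{Lk}
(\partial_\tau-\partial_z^2)b_k+\nu\,\partial_z\pi_k+G_k=0,
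\end{equation}
where, with $\beta_{-2}=0$ and $\pi_{-1}=0$,
\begin{align*}
G_k={}&(\partial_\tau-\partial_z^2)\cC b_{k-1}
-(2\nu\cdot\nabla+\Delta d)\partial_z\beta_{k-1}
+(\partial_t-\Delta)\beta_{k-2}+\nabla\pi_{k-1}\\
&+\sum_{\substack{i+j=k-2\\ i,j\ge-1}}
\big[(u_i+\beta_i)\cdot\nabla\beta_j+\beta_i\cdot\nabla u_j\big]
+\sum_{\substack{i+j=k-1\\ i\ge0,\ j\ge-1}}\gamma_i\,\partial_z\beta_j .
\end{align*}
This is a layer profile that involves only $u_j$, $b_j$, $\pi_j$ with $j<k$.

\medskip
\noindent\textit{Step 2: the profiles.}
For $k=0,1,2,3$ in turn, we construct $b_k$, $\pi_k$ and
$u_k=v_k+w_k+\nabla\theta_k$, where $v_k=\av{u_k}$.

(a) Put $w_0=W^\sharp\sin\tau$. For $k\ge1$, let $w_k$ be the solution of mean
zero of
\[
\partial_\tau w_k=-P(\cos\tau\,\cB u_{k-1}+H_{k-2})^\sim .
\]
Let $\theta_k$ be harmonic, with $\av{\theta_k}=0$ and
$\partial_\nu\theta_k=-\cC\tilde b_{k-1}\cdot\nu$ on $\Gamma$ at $z=0$. These
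choices give the oscillating part of \eqref{Ik} and the oscillating normal part
of \eqref{Bk}.

(b) Put $\pi_k=\int_z^\infty G_k\cdot\nu\,dz'$. The tangential part of
\eqref{Lk} is an ordinary differential equation in $z$ for each Fourier mode
$e^{il\tau}$. For $l\ne0$ it has one decaying solution with any prescribed value
at $z=0$. We prescribe
$\tilde b_k|_{z=0}=-\chi(\tilde u_k+\cC\tilde b_{k-1}|_{z=0})_{\tan}$, which
completes the oscillating part of \eqref{Bk}. For $l=0$ the decaying solution
is
\begin{equation}\label{mean}
\av{b_k}(z)=\int_z^\infty(z'-z)\av{G_k}_{\tan}(z')\,dz' .
\end{equation}
Both $\pi_k$ and $b_k$ are layer profiles.

(c) Put $v_0=v$. For $k\ge1$, let $v_k$ solve
\[
\av{\cos\tau\,\cB w_{k+1}+H_k}+\nabla q_k=0,\quad\dv v_k=0,\quad
v_k|_\Gamma=-\av{\beta_k}|_{z=0},\quad v_k(t_0)=0,
\]
with $w_{k+1}$ given by the formula in (a). The unknown $v_k$ enters $w_{k+1}$
only through $-\sin\tau\,P\cB v_k$, which does not contribute to the mean. So
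this is the system for
$(\partial_t-\Delta)v_k+v\cdot\nabla v_k+v_k\cdot\nabla v$, with a known source
and known boundary values of zero flux. By induction, all the profiles other
than $v_0$ vanish for $t\le2t_0$. Hence $v_k$ is smooth.

We check the mean part of \eqref{Ik}. For $k=0$ it holds because $\cB W$ is
supported in $\omega$. For $k=1$ it follows from
$\cB u_0=\cB v+\sin\tau\,\cB W^\sharp$. This formula also shows that $w_1$
contains only the modes $\sin\tau$ and $\cos2\tau$, so that
\begin{equation}\label{w1}
\av{w_1\cos\tau}=0 .
\end{equation}
For $k=2$ the mean is therefore
$\cN(v)+\av{\tilde u_0\cdot\nabla\tilde u_0}$. It is $\equiv0$ because the curl
of $\tilde u_0$ has compact support in $\omega\times(0,T)$. For $k=3$ the mean
part is the equation of $v_1$.

The mean part of \eqref{Bk} holds for $k=1,2,3$ by (c). To get \eqref{Bk} for
$k=4$, let $u_4$ be a solenoidal extension of the trace of $-\cC b_3|_{z=0}$,
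vanishing for $t\le 2t_0$.

\medskip
\noindent\textit{Step 3: the slip.}
There remains the mean part of \eqref{Bk} for $k=0$. It says that
$\av{b_0}=-\cS(U)$ on $\Gamma$ at $z=0$. Put
\[
\Theta=\cos\tau-\re e^{i\tau-\kappa z},\qquad \Theta_1=\int_0^z\Theta\,dz' .
\]
On $\Gamma$ we have $u_{-1}+b_{-1}=\Theta U$. Since $\dv W=0$, we also have
$m_{-1}=-\cos\tau\dv_\Gamma U$ there, and thus
$\gamma_0=-\Theta_1\dv_\Gamma U$. The linear terms of $G_0$ have mean zero, so
\[
\av{G_0}_{\tan}=\big(\av{\Theta^2}-\tfrac12\big)\nabla_UU
-\av{\Theta_1\partial_z\Theta}\,U\dv_\Gamma U\qquad\text{on }\Gamma .
\]
A direct calculation gives
\[
\av{\Theta^2}-\tfrac12=\tfrac12e^{-\sqrt2z}-\re e^{-\kappa z},\qquad
\av{\Theta_1\partial_z\Theta}=\tfrac12\re\big[(\kappa z-i)e^{-\kappa z}\big].
\]
Since $\int_0^\infty ze^{-\kappa z}dz=-i$ and
$\int_0^\infty\kappa z^2e^{-\kappa z}dz=-2i$, the integrals of these two
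functions against $z\,dz$ are $\frac14$ and $-\frac12$. By \eqref{mean},
$\av{b_0}(0)=\frac14\nabla_UU+\frac12U\dv_\Gamma U=-\cS(U)$, as required.

Thus $u^a$ is solenoidal and equals $g$ on $\Sigma$, and \eqref{Ik} and
\eqref{Lk} hold for $0\le k\le3$. The remaining terms of $\cN(u^a)$ are bounded
profiles multiplied by $\eps^j$ with $j\geq2$. Consequently
\[
\cN(u^a)+\nabla p^a=f^\eps+E,\qquad
f^\eps\in C_c^\infty(\omega\times(0,T))^N,\qquad\|E\|_\infty\le C\eps^2 .
\]
At $t=T$ the profiles $u_{-1}$, $b_{-1}$ and $\tilde u_0$ vanish, so
$|u^a(T)-v(T)|_4\le C\eps^{1/4}$.

\medskip
\noindent\textit{Step 4: the remainder.}
Let $u^\eps=u^a+r$ as in fact (iv) of Section 2, with $r(t_0)=0$. Let $C_H$ be
the constant in Hardy's inequality $|r/d|_2^2\le C_H|\nabla r|_2^2$, and put
$c_0=1/(8C_H)$. We have $|\partial_zb_{-1}|\le(c_0+Cd)e^{-z/\sqrt2}$ and
$z^2e^{-z/\sqrt2}\le2$. Hence
\[
|\nabla(u^a-\eps^{-1}W\cos\tau)|\le\frac{2c_0+C\eps}{d^2}+C,\qquad
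|u^a|+d|\nabla u^a|\le\frac C\eps .
\]
Put $J=\int_\Omega(r\cdot\nabla W)\cdot r$. Then
\[
\eps^{-1}J\cos\tau=\frac d{dt}(\eps J\sin\tau)-\eps J'\sin\tau,\qquad
|J'|\le C|r|_2(|r|_2+|\partial_tr|_2).
\]
For small $\eps$, \eqref{en0} therefore gives
\[
\frac d{dt}\Big(\frac12|r|_2^2+\eps J\sin\tau\Big)+\frac12|\nabla r|_2^2
\le C\eps|\partial_tr|_2|r|_2+C|r|_2^2+C\eps^4 .
\]
As long as $|\nabla r|_2\le1$, \eqref{en1} and Hardy's inequality give
\[
|\partial_tr|_2^2+\frac d{dt}|\nabla r|_2^2\le C_1\eps^{-2}|\nabla r|_2^2+C\eps^4 .
\]
Multiply this by $\eps^2/(2C_1)$ and add it to the preceding inequality. By
Young's inequality, the quantity
\[
\mathcal E=\frac12|r|_2^2+\eps J\sin\tau+\frac{\eps^2}{2C_1}|\nabla r|_2^2
\ \ge\ \frac14|r|_2^2+\frac{\eps^2}{2C_1}|\nabla r|_2^2
\]
satisfies $\mathcal E'\le C\mathcal E+C\eps^4$. So $|r|_2\le C\eps^2$ and
$|\nabla r|_2\le C\eps$. By continuity, $r$ exists and obeys these bounds up to
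time $T$ when $\eps$ is small. This proves the first assertion.

\medskip
\noindent\textit{Step 5: the torque.}
By cutting off a vector potential (or stream function) of $K$, choose
$K_1\in\cV$ equal to $K$ on $\omega$. Put $\fq(y,y')=-\int y\cdot(DK_1)y'$.
Testing the equation with $K_1$ gives
\begin{equation}\label{test}
\iint_Qf^\eps\cdot K=\Big[\int_\Omega u^\eps\cdot K_1\Big]_0^T
-\iint_Qu^\eps\cdot\Delta K_1+\int_0^T\fq(u^\eps,u^\eps)\,dt .
\end{equation}
Suppose that $y$ and $y'$ are solenoidal, with curls supported in $\omega$.
Then $y\cdot\nabla y'+y'\cdot\nabla y-\nabla(y\cdot y')$ is supported in
$\omega$, so it has the same integral against $K_1$ and against $K$.
Integrating by parts in both, we get
\begin{equation}\label{q}
2\fq(y,y')=\int_\Gamma(y\cdot K)(y'\cdot\nn)+(y'\cdot K)(y\cdot\nn).
\end{equation}
In particular, $\fq$ vanishes on $\cP\times\cP$. Step 2(a) gives
$\partial_\nn\theta_0=-\cos(\tau-\frac\pi4)\dv_\Gamma U$. By \eqref{killing},
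it follows that $\fq(W,\tilde u_0)=0$.

On $\supp K_1$ we have $u^\eps=\eps^{-1}W\cos\tau+u_0+\eps u_1+O(\eps^2)$ in
$L^2$, uniformly in $t$; here $u_0$ and $u_1$ are the profiles of Step 2. Insert
this in \eqref{test}. The time integral of a profile of mean zero is
$O(\eps^2)$. Using \eqref{w1}, and \eqref{test} for $v$, we obtain
\begin{equation}\label{limit}
\lim_{\eps\to0}\iint_Qf^\eps\cdot K=\iint_Qf\cdot K
+\int_0^T\av{\fq(\tilde u_0,\tilde u_0)+2\cos\tau\,\fq(W,\nabla\theta_1)}\,dt .
\end{equation}

Neither $\theta_0$ nor $G_0$ depends on $W^\sharp$. The field $W^\sharp$ adds
$-\chi W^\sharp_{\tan}\im e^{i\tau-\kappa z}$ to $b_0$, and hence adds
$-\sin(\tau-\frac\pi4)\dv_\Gamma U^\sharp$ to $\partial_\nn\theta_1$. By
\eqref{q} and the polarized form of \eqref{killing}, its total contribution to
\eqref{limit} is
\[
\frac1{2\sqrt2}\iint_\Sigma\big[(U\cdot K)\dv_\Gamma U^\sharp
-(U^\sharp\cdot K)\dv_\Gamma U\big]
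=\frac1{\sqrt2}\int_0^Ta^2\,dt\int_\Gamma(W_0\cdot K)\dv_\Gamma W_0^\sharp .
\]
Suppose this linear form in $W_0^\sharp$ were zero. By Lemma \ref{runge}(ii),
$W_0\cdot K$ would be harmonic, hence constant, on each component of $\Gamma$.
But it is the derivative of a function along a Killing field, so it has mean
zero on each component. It would therefore vanish, contrary to the hypothesis.
So we can choose $W_0^\sharp$ for which the limit \eqref{limit} is zero.
\end{proof}

Let $\cK$ be the space of rigid fields $K$ with $K\cdot e=0$ everywhere. Its
elements are the constants $c\perp e$ when $N=2$, and the fields
$c+c'\,e\times x$ with $c\perp e$, $c'\in\R$ when $N=3$. Let $\cK_0$ be the
subspace of those that are tangent to $\Gamma$. No nonzero constant is tangent
to $\Gamma$, so $\dim\cK_0\le1$. Define
\[
\cF_0=C_c^\infty(\omega)\,e\ \subset\
\cF_1=C_c^\infty(\omega)^N\cap\cK^\perp\ \subset\
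\cF_2=C_c^\infty(\omega)^N\cap\cK_0^\perp,
\]
where orthogonality is in $L^2(\Omega)$. Let $\cR_i$ be the closure in $X$ of
the set of final values of the strong no-slip solutions that start from $u_0$
and whose forces are finite sums $\sum c_l(t)F_l(x)$, with
$c_l\in C_c^\infty(0,T)$ and $F_l\in\cF_i$. By Lemma \ref{pert}, $\cR_i$ does
not change if we allow all forces in $L^2(Q)$ with values in $\cF_i$.

\begin{lemma}\label{r2}
$\cR_2=X$.
\end{lemma}

\begin{proof}
Suppose first that some motion $(v,f,0)$ exists. Since $\cV$ is dense in $X$,
Lemmas \ref{return} and \ref{slips} give a motion which ends as close as we
wish to a given element of $X$, and whose wall velocity is
$\sum_{j=1}^Ma_j^2\cS(W_j)$. Replacing each term by $n$ copies of
$(a_j/\sqrt n)^2\cS(W_j)$, we may assume that $|a_jW_j|\le c_0$ on $\Sigma$. If
$\cK_0=\R K\ne\{0\}$, we may also assume that $a_MW_M\cdot K$ is not
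identically zero on $\Sigma$. Indeed, by Lemma \ref{runge}(ii) we can append an
arbitrarily small term with this property.

Apply Proposition \ref{stream} $M$ times, each time to the motion produced by
the previous application. We obtain a motion $(u,f',0)$ that still ends as
close as we wish to the target.

A motion $(v,f,0)$ does exist. The free solution is a motion on some short
interval $[0,T_1]$, $T_1<T$. By what we have just proved, we can reach an
arbitrarily small state at time $T_1$. By Lemma \ref{pert}, the free solution
from such a state is strong up to time $T$.

If $\cK_0=\{0\}$ the proof is complete. Otherwise put
$L(t)=\int_0^t\int_\Omega f'\cdot K$. By the second assertion of Proposition
\ref{stream}, used in the last application, $|L(T)|$ is as small as we wish.
Since $K$ has nonzero curl, there is a solenoidal
$\Psi\in C_c^\infty(\omega)^N$ with $\int\Psi\cdot K=1$. The field $u-L\Psi$ is
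a strong no-slip solution with the force
\[
f'-L'\Psi+\dv\big(2L\,D\Psi-L(u\otimes\Psi+\Psi\otimes u)
+L^2\Psi\otimes\Psi\big).
\]
The matrix in parentheses is symmetric and supported in $\omega$. So this force
belongs to $\cF_2$ at each time. The final value is $u(T)-L(T)\Psi$, which is
as close as we wish to the target.
\end{proof}

\begin{lemma}\label{r1}
$\cR_2\subset\cR_1$.
\end{lemma}

\begin{proof}
For $W\in\cP$, the field $\mathcal Q(W)=W\cdot\nabla W-\frac12\nabla|W|^2$
belongs to $C_c^\infty(\omega)^N$, and
\[
\int_\Omega\mathcal Q(W)\cdot K=-\mathfrak m_W(K),\qquad
\mathfrak m_W(K)=\frac12\int_\Gamma|W|^2K\cdot\nn\qquad(K\in\cK).
\]
The finite sums of the forms $\mathfrak m_W$ with $W\in P\cF_1$ make up a convex
cone in the dual of $\cK/\cK_0$. We claim that this cone is the whole dual.

If not, there is $K\in\cK\setminus\cK_0$ with $\mathfrak m_W(K)\ge0$ for all
$W\in P\cF_1$. Since $\int_\Gamma K\cdot\nn=0$, we have $K\cdot\nn<0$ on a
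nonempty open set $\Gamma'\subset\Gamma$. The $L^2(\Gamma)$ closure of the
traces of $P\cF_1$ has finite codimension in that of the traces of $\cP$. By
Lemma \ref{runge}(ii), the latter contains the infinite-dimensional space
$\nabla_\Gamma C_c^\infty(\Gamma')$. So the former contains a nonzero field $U$
supported in $\Gamma'$. Then $\int_\Gamma|U|^2K\cdot\nn<0$, a contradiction.

By the claim, for each $F\in\cF_2$ there are $W_j\in P\cF_1$ with
$F+\sum\mathcal Q(W_j)\in\cF_1$. Now take a force $\sum c_lF_l$ with
$F_l\in\cF_2$, and apply this to the fields $\pm F_l$. By \eqref{squares}, the
force equals $f-\dv M$ up to a gradient, where $f$ is a finite sum of the same
type with values in $\cF_1$, and
\[
M=\sum_{j=1}^Ja_j(t)^2\,W_j\otimes W_j,\qquad
W_j=PF_j',\quad F_j'\in\cF_1,\quad a_j\in C_c^\infty(0,T).
\]
Let $f_n=\partial_t\sum_j\sqrt2\,a_j(t)\sin(jnt)F'_j$, and let $w_n$ be as in
Proposition \ref{relax}. We assert that
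\begin{equation}\label{wn}
w_n-\sum_j\sqrt2\,a_j\sin(jnt)\,W_j\to0\quad\text{in }C([0,T];X).
\end{equation}
It suffices to treat one term, with frequency $\Lambda=jn$. By fact (ii) of
Section 2, $Z=i\Lambda(i\Lambda+A)^{-1}W$ tends to $W$ in $L^4$. Moreover,
\[
(\partial_t+A)\im(ae^{i\Lambda t}Z)=\partial_t(a\sin\Lambda t)\,W
+\im\big(a'e^{i\Lambda t}(Z-W)\big).
\]
Duhamel's formula now gives \eqref{wn}. The frequencies $jn$ are distinct, so
the hypotheses of Proposition \ref{relax} hold. Since $f+f_n$ takes its values
in $\cF_1$, the lemma follows.
\end{proof}

\begin{lemma}\label{r0}
$\cR_1\subset\cR_0$.
\end{lemma}

\begin{proof}
Let $F\in\cF_1$. On the space of rigid fields, the forms
$K\mapsto\int\varphi\,e\cdot K$ with $\varphi\in C_c^\infty(\omega)$ have the
common kernel $\cK$. So there is $\varphi$ such that $F-\varphi e$ is
orthogonal to all rigid fields.

We show that $F-\varphi e=\dv R$ for a symmetric
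$R\in C_c^\infty(\omega)^{N\times N}$. In a ball, a test function of integral
zero is the divergence of a test field. Orthogonality to constants thus gives
$F-\varphi e=\dv M$ with $M\in C_c^\infty(\omega)^{N\times N}$. Orthogonality to
rotations gives $\int(M_{ij}-M_{ji})=0$. Hence
$M_{ij}-M_{ji}=\sum_k\partial_kS_{ijk}$, with test functions
$S_{ijk}=-S_{jik}$. Put
\[
R_{ij}=M_{ij}-\frac12\sum_k\partial_k(S_{ijk}-S_{ikj}-S_{jki}).
\]
This matrix is symmetric. The expression in parentheses is skew in $(j,k)$, so
$\dv R=\dv M$.

A force $\sum c_lF_l$ with $F_l\in\cF_1$ therefore has the form $h_0e+\dv R$,
where $h_0$ and the symmetric matrix $R$ are smooth with compact support in
$\omega\times(0,T)$. Apply Lemma \ref{waves} with $\eta=1$ and $\Lambda=n$, and
call the resulting fields $w_n$ and $h_n$. Up to a gradient, the force is
$h_0e-\dv(\rho\,\mathrm{Id}-R)$. The $w_n$ satisfy the hypotheses of
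Proposition \ref{relax} with $M=\rho\,\mathrm{Id}-R$ and $f_n=h_ne$. Since
$(h_0+h_n)e$ takes its values in $\cF_0$, the lemma follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{th-glo}.}
Lemmas \ref{r2}, \ref{r1} and \ref{r0} give $\cR_0=X$, which proves (i). For
(ii), let $\delta$ be given by Theorem \ref{th-loc} for the trajectory $\ub$ on
$[T/2,T]$. By (i), applied on $[0,T/2]$, a control in
$C_c^\infty(\omega\times(0,T/2))$ produces a strong solution with
$|u(T/2)-\ub(T/2)|_4\le\delta$. Theorem \ref{th-loc} then steers $u(T/2)$ to
$\ub(T)$. Both controls vanish near $t=T/2$, so together they form a control in
$C^k(\overline Q)$. \hfill$\Box$

\end{document}
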